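\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\Hout}{H_{\mathrm{out}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

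\begin{document}

\title{\large\textbf{GROMOV-WITTEN THEORY OF EVEN DIMENSIONAL NODAL DEGENERATIONS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a smooth projective variety $X$ of even dimension $n\geq 4$ degenerate to a variety with $r$ nodes, and let $Y$ be the blow-up of the nodes. We express the descendant Gromov-Witten invariants of $Y$, in all genera and with arbitrary insertions, through those of $X$ and the classes of the vanishing cycles. The formula depends only on $n$, and needs no hypothesis on $X$. In genus zero it shows that the big quantum cohomology of $Y$ is the product of that of $X$ and of $r(n-2)$ points. In particular, one is generically semisimple if and only if the other is. This is the quantum counterpart of Kuznetsov's simultaneous categorical resolution.
\end{abstract}

\tableofcontents

\section{Introduction}

The vanishing cycles of a Lefschetz pencil span the part of the cohomology that the quantum Lefschetz theorem does not reach. Hu studied Gromov-Witten invariants with such insertions by combining the WDVV equations with the Picard-Lefschetz reflections (\cite{Hu15}, \cite{Hu21}). In this way he proved that even dimensional intersections of two quadrics have generically semisimple quantum cohomology, as Dubrovin's conjecture \cite{Dub98} predicts. For approaches by degeneration see \cite{ABPZ21} and \cite{Gub25}. A reflection retains only a small part of the nodal degeneration that produces it. In this paper we determine the full effect of such a degeneration on Gromov-Witten theory, for every variety of even dimension $n\geq 4$.

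By a \emph{nodal degeneration} we mean a projective flat family $\mathcal{X}$ over a smooth curve, with smooth total space, whose special fiber $X_0$ has only ordinary double points. Let $X$ be a nearby smooth fiber. Let $Y$ be the blow-up of $X_0$ at its $r$ nodes, with exceptional quadrics $E_1,\dots,E_r$.

For surfaces, $X$ and $Y$ are deformation equivalent. This simultaneous resolution underlies the formula of Abramovich, Bertram and Vakil (\cite{AB01}, \cite{Vak00}). In dimension $n\geq 4$ the two varieties have different Betti numbers. However, for even $n$, Kuznetsov \cite{Kuz21} showed that a simultaneous resolution exists for derived categories: $D^b(X)$ is a deformation of the orthogonal to $r(n-2)$ exceptional objects in $D^b(Y)$. Dubrovin's philosophy then predicts that the quantum cohomology of $Y$ differs from that of $X$ by $r(n-2)$ points. We prove this, together with its extension to all genera.

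Let $\cD_X$ and $\cD_Y$ be the total descendant potentials. Let $\delta_j$ be the class of the $j$-th vanishing cycle, scaled so that $(\delta_j,\delta_j)=-2$, and let $q_j$ be the Novikov variable of a line in $E_j$.

\begin{theorem}[Transition formula]\label{thm-main-intro}(= Theorem \ref{thm-main})
For every even $n\geq 4$ there are a product $\cT$ of $n-2$ Witten-Kontsevich functions, a composition of three Givental operators
\[
\sO=\widehat{S}_\circ^{\,-1}\ \widehat{R}_\circ\ \big(e^{q^{-1/2}\delta/z}\big)^{\wedge},
\]
and a nonzero constant $c=c(q,\hbar)$, with the following property. For every nodal degeneration of dimension $n$,
\[
c_1\cdots c_r\,\cD_Y=\sO_1\cdots\sO_r\big(\cD_X\,\cT_1\cdots\cT_r\big),
\]
where the index $j$ denotes a copy attached to the $j$-th node.
\end{theorem}

The matrices $S_\circ$ and $R_\circ$ are computed from one hypergeometric equation; see Section \ref{sec-genus0}. That the invariants of $Y$ determine those of $X$ follows from the degeneration formula and \cite{MP06}. The theorem gives the opposite direction. Curves through the nodes, with any multiplicities, are counted by the invariants of the smooth fiber. In genus zero the formula takes the following form.

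\begin{theorem}[Decomposition]\label{thm-QH-intro}(= Theorem \ref{thm-QH})
After adjoining the $q_j^{\pm 1/(n-2)}$ and making an invertible formal change of variables, the big quantum connection of $Y$ is isomorphic to the direct sum of those of $X$ and of $r(n-2)$ points. The isomorphism respects the pairings, and induces a decomposition of the big quantum cohomology ring.
\end{theorem}

\begin{corollary}\label{cor-intro}(= Corollaries \ref{cor-ss} and \ref{cor-ADE})
The quantum cohomology of $X$ is generically semisimple if and only if that of $Y$ is. The same holds when $X_0$ has simple (ADE) singularities, the family is versal at them, and $Y$ is obtained by repeatedly blowing up singular points.
\end{corollary}

Theorem \ref{thm-QH-intro} has the same shape as Iritani's blow-up formula \cite{Iri23}, on which the birational invariants of \cite{KKPY25} are built. Here it compares two varieties that need not be birational. The two formulas can be combined. For instance, the semisimplicity of even dimensional intersections of two quadrics follows by projecting from a node, without computing any correlator of these varieties (Example \ref{ex-22}).

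Let us describe the proof. The simplest nodal degeneration is that of a quadric to a quadric cone. In this case we expand the quantum differential equations of $Y$ at $q=\infty$. We find a solution with half-integral exponents, and show that it describes the quantum cohomology of the quadric in the direction of the vanishing cycle. Both theories are semisimple, so Teleman's theorem \cite{Tel12} carries the comparison to all genera. We then show that this one example implies the general case. In the degeneration formula, $X$ and $Y$ differ only by the \emph{cap} glued in at each node. The relative invariants of the two caps are extracted from the example by the same differential operators, and these operators commute with $\sO$.

Reduction to a semisimple local model was used for simple flops in \cite{ILLW12}. The extraction of relative invariants is a form of the relative/absolute correspondence of \cite{MP06} and \cite{HLR08}. For threefold nodes, the smoothing is compared with a small resolution in \cite{LR01} and \cite{LLW15}. Other extremal transitions are studied in genus zero, for special classes of varieties, in \cite{IX15} and \cite{MS20}. Expansions at $q=\infty$ for toric blow-ups appear in \cite{AS18}. Our results are formal in the Novikov variables, so they make no assertion about Stokes matrices. They do not cover odd dimensions, where the link of a node is not a rational homology sphere.

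The paper is organized as follows. Section \ref{sec-prelim} collects the results that we use. In Section \ref{sec-genus0} we treat the quadric cone in genus zero. In Section \ref{sec-allgenera} we define $\sO$ and treat the quadric cone in all genera. In Section \ref{sec-locality} we prove the transition formula. In Section \ref{sec-QH} we deduce the statements on quantum cohomology and give examples.

\section{Preliminaries}\label{sec-prelim}

\subsection{Properties of Gromov-Witten invariants}

Varieties are over $\C$, cohomology has complex coefficients, and $\deg$ is half the cohomological degree. Let $W$ be smooth and projective of dimension $n$, with Poincar\'e pairing $(\cdot,\cdot)$, unit $\one$ and point class $p$. For $t=\sum_k t_kz^k$ with $t_k\in H^*(W)$, put
\[
\cD_W(t)=\exp\sum_{g,m,\beta}\frac{\hbar^{g-1}Q^\beta}{m!}\langle t(\psi),\dots,t(\psi)\rangle_{g,m,\beta}.
\]
A correlator with insertions $\psi^{k_i}\gamma_i$ vanishes unless
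\begin{equation}\label{eq-Dim}\tag{Dim}
\sum_i(k_i+\deg\gamma_i-1)=(n-3)(1-g)+c_1(W)\cdot\beta .
\end{equation}
We write $\star_\tau$ for the big quantum product and $\diamond$ for the small one. The fundamental solution $S_\tau=1+O(z^{-1})$ is defined by
\[
(S_\tau a,b)=(a,b)+\sum_{m,\beta}\frac{Q^\beta}{m!}\Big\langle \frac{a}{z-\psi},b,\tau,\dots,\tau\Big\rangle_{0,m+2,\beta}.
\]
It is \emph{symplectic}, i.e. $S^*(-z)S(z)=1$. For a divisor class $D$ let $\partial^DQ^\beta=(D\cdot\beta)Q^\beta$. Then
\begin{equation}\label{eq-S}
z\partial_vS=(v\star)S,\qquad z\partial^DS=(D\star)S-S(D\cup).
\end{equation}
So $S^*$ intertwines $z\partial^D+D\star$ with $z\partial^D+D\cup$. The $J$-function is $S^*\one$.

Suppose that $W$ degenerates to a union $W_1\cup_EW_2$ of smooth varieties meeting transversally, in a smooth total space. For insertions that extend over the family, the degeneration formula (\cite{LR01}, \cite{Li02}) reads
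\begin{equation}\label{eq-Deg}\tag{Deg}
\cD_W=\sum_\mu \mathfrak{z}(\mu)\,\hbar^{\ell(\mu)}\,Z_{W_1/E}(\mu)\,Z_{W_2/E}(\mu^\vee).
\end{equation}
Here $\mu$ runs over partitions weighted by a basis of $H^*(E)$, of size $|\mu|$ and length $\ell(\mu)$. The partition $\mu^\vee$ has the dual weights, and $\mathfrak{z}(\mu)=|\mathrm{Aut}\,\mu|\prod\mu_i$. The $Z$'s are the generating series of possibly disconnected relative invariants, and curve classes are recorded in the total space.

\subsection{Quantization}\label{sec-quant}

Our references are \cite{Giv01} and \cite{Giv03}. Let $V$ be a space with a pairing and a distinguished vector $\one$. A series in $t\in V[[z]]$ is also regarded as a function of $v=t-z\one$. For symplectic $S=1+O(z^{-1})$ and symplectic $R=R_0+R_1z+\cdots$, the latter possibly between two such spaces,
\begin{equation}\label{eq-quant}
(\widehat{S}^{-1}Z)(v)=e^{\mathcal{W}(v,v)/2\hbar}\,Z([Sv]_+),\qquad
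(\widehat{R}Z)(v)=\big(e^{\hbar\Delta/2}Z\big)(R^{-1}v).
\end{equation}
The quadratic form $\mathcal{W}$ and the second order operator $\Delta$ have the coefficients
\[
\sum\mathcal{W}_{kl}w^{-k}z^{-l}=\frac{S^*(w)S(z)-1}{w^{-1}+z^{-1}},\qquad
\sum\Delta_{kl}(-w)^k(-z)^l=\frac{R^*(w)R(z)-1}{w+z}.
\]
We call a potential \emph{tame} if its correlators at $Q=0$ vanish for $\sum k_i>3g-3+m$, and if $\sum(k_i-1)$ is bounded above on the nonzero correlators of each genus and degree. On tame potentials, each coefficient of $\widehat RZ$ is a finite graph sum. A further condition is needed if $R_0$ does not match the units. In our case the units will differ, modulo $Q$, by a multiple of $p$, and the resulting translation is finite by (\ref{eq-Dim}).

We write $\doteq$ for equality up to a nonzero factor independent of $t$. We use the following facts.

\begin{enumerate}
\item[(Q1)] Quantization is multiplicative on transformations of type $S$, and on those of type $R$.

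\item[(Q2)] Let $G,G'\equiv 1 \bmod Q$ be of type $S$, and polynomial in $z^{-1}$ at each order in $Q$. Let $R$ be of type $R$ and $R_\circ=R|_{Q=0}$. If $RG=G'R_\circ$, then $\widehat R\widehat G\doteq\widehat{G}'\widehat R_\circ$ on tame potentials.

Indeed, $RR_\circ^{-1}$, $R_\circ GR_\circ^{-1}$ and $G'$ are exponentials of infinitesimal symplectic transformations divisible by $Q$, with a finite pole in $z$ at each order. Quantization is a projective representation of this Lie algebra, and is compatible up to constants with conjugation by $\widehat R_\circ$. The Campbell-Hausdorff series is finite at each order in $Q$.

\item[(Q3)] (\cite{KM98}, \cite{Giv01}) $\cD_W\doteq\widehat S_\tau^{-1}\cA_{W,\tau}$, where $\cA_{W,\tau}$ is the ancestor potential.

\item[(Q4)] Let $e_i$ be an orthonormal basis and $a=\sum a_ie_i$, with $a_i$ invertible. Let $\cT_a$ be the product of Witten-Kontsevich functions with unit $a$. Its correlators in the direction $e_i$ are $a_i^{2-2g-m}\int_{\overline{\mathcal M}_{g,m}}\prod\psi_j^{k_j}$. By the string equation, it is fixed by $(e^{u/z})^\wedge$ for diagonal $u$. By the dilaton equation, $\cT_a\doteq\cT_{a'}$ as functions of $v$ whenever all $a_i'/a_i-1$ have positive $Q$-adic valuation.

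\item[(Q5)] (\cite{Giv01}, \cite{Tel12}) Let $U$ be the multiplication by the Euler field at $\tau$, and let $\mathrm{gr}=\deg-\frac n2$. Suppose that $U$ has distinct eigenvalues $u_i$ in an algebraically closed coefficient field. Up to the signs of its columns, there is a unique symplectic $\mathbf{R}=\mathbf{R}_0+\mathbf{R}_1z+\cdots$ such that $z\partial_z+\mathrm{gr}+U/z$ annihilates $\mathbf{R}e^{u/z}$. Then $\cA_{W,\tau}\doteq\widehat{\mathbf{R}}\cT_a$, with $a=\mathbf{R}_0^{-1}\one$.
\end{enumerate}

\subsection{Cohomology of a nodal degeneration}\label{sec-coh}

From now on $n\geq4$ is even. Each $E_j$ is a quadric of odd dimension with normal bundle $\mathcal{O}(-1)$. The link of a node is the unit tangent bundle of $S^n$, which is a rational homology sphere. Let $\Hout$ be the cohomology of the smooth locus of $X_0$ in real degrees $0<i<2n-1$, together with its compactly supported cohomology in degree $2n-1$. All these classes have representatives that vanish near the nodes. The Mayer-Vietoris sequence gives orthogonal decompositions
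\begin{equation}\label{eq-split}
H^*(X)=\Hout\oplus\langle\one,\ \delta_j,\ p\rangle,\qquad
H^*(Y)=\Hout\oplus\langle\one,\ E_j,\dots,E_j^{n-1},\ p\rangle,
\end{equation}
where $1\leq j\leq r$. We have $\delta_j^2=-2p$. We denote the corresponding coordinates of $t$ by $t^{\mathrm{out}}$, $t^{\one}$, $t^{\delta_j}$, $t^p$ and so on. All odd classes lie in $\Hout$, where our operators act trivially.

We have $H_2(X)=H_2(X_0)$, and use Novikov variables $Q^\beta$ for this group. A curve class $\beta$ on $Y$ is recorded by $Q^{\bar\beta}\prod_j q_j^{-E_j\cdot\beta}$, where $\bar\beta$ is its image in $X_0$. Since $E_j$ has discrepancy $n-2$, we have $\deg q_j=n-2$. Put
\[
K=\C[q_1^{\pm1/(n-2)},\dots,q_r^{\pm1/(n-2)}],\qquad x_j=q_j^{-1/2}\in K .
\]
For fixed $\bar\beta$, the numbers $E_j\cdot\beta$ are bounded above on effective classes. So by (\ref{eq-Dim}), both $\cD_X$ and $\cD_Y$ lie in $K((\hbar))[[Q,t]]$.

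\section{The quadric cone in genus zero}\label{sec-genus0}

In this section and the next, $M\subset\PP^{n+1}$ is a smooth quadric, and $N$ is the blow-up of a quadric cone at its vertex, with exceptional divisor $E$. Let $H$ be the hyperplane class on either variety, and let $h=H-E$. Then $N$ is a $\PP^1$-bundle over $E$, and $h$ is the pullback of the hyperplane class of $E$. We have $\Hout=\langle H,\dots,H^{n-1}\rangle$ and $H^n=2p$. All series and maps below are homogeneous for the grading
\[
\deg Q=n,\qquad \deg q=n-2,\qquad \deg x=1-\tfrac n2,\qquad \deg z=1 .
\]
For $m<0$ we set $\prod_{j=1}^ma_j=\prod_{j=m+1}^0a_j^{-1}$.

\subsection{The quantum differential equations of \texorpdfstring{$N$}{N}}

On $H^*(N)[z,Q/q,q]$ consider the operators $\theta_H=zQ\partial_Q+H\diamond$, $\theta_E=-zq\partial_q+E\diamond$ and $\theta_h=\theta_H-\theta_E$.

\begin{lemma}\label{lem-presentation}
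Over the ring $\C[z]\langle Q/q,q,\theta_H,\theta_E\rangle$, this module is generated by $\one$, and the annihilator of $\one$ is the left ideal generated by
\begin{equation}\label{eq-box}
\square_1=\theta_H\theta_E-Q/q,\qquad \square_2=\theta_h^n-2q(2\theta_h+z)\theta_E .
\end{equation}
\end{lemma}
\begin{proof}
The variety $N$ is a hypersurface of the nef class $2h$ in the blow-up of $\PP^{n+1}$ at a point. Its cohomology is $\C[H,E]/(HE,h^n)$, and both $Q/q$ and $q$ have degree at least 2. So the mirror theorem \cite{Giv98} holds with trivial mirror map, and gives
\[
J_N=\sum_{d,k\geq0}Q^dq^{k-d}\prod_{j=1}^k\frac{2(2h+(2j-1)z)}{(h+jz)^n}\cdot\frac{1}{\prod_{j=1}^d(H+jz)\prod_{j=1}^{d-k}(E+jz)} .
\]
Comparing consecutive terms gives $\square_1\one=\square_2\one=0$. Choose $2n$ monomials in $H,E$ that form a basis of $H^*(N)$. By induction on the degree, the same monomials in $\theta_H,\theta_E$ span the quotient by the left ideal over $\C[z,Q/q,q]$. Applied to $\one$, they form a basis of the module.
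\end{proof}

\subsection{A solution at \texorpdfstring{$q=\infty$}{q=infinity}}

On $H^*(M)[z^{\pm1}][[Q,x]]$ we put
\[
\theta_H=zQ\partial_Q+H\cup,\qquad y=z\partial_x,\qquad \theta_E=-zq\partial_q=\tfrac12xy .
\]
Define $I=\sum Q^dx^{2m}I_{d,m}$, summed over $d\in\mathbb{Z}_{\geq0}$ and $m\in\frac12\mathbb{Z}_{\geq0}$, as follows. For integral $m$,
\[
I_{d,m}=\frac{1}{m!\,z^m\prod_{j=1}^d(H+jz)}\prod_{j=1}^{d-m}\frac{2(2H+(2j-1)z)}{(H+jz)^n}.
\]
For $m=d+l+\frac12$ with $l\in\mathbb{Z}_{\geq0}$,
\[
I_{d,m}=\frac{\delta}{2\,d!\,z^d\prod_{i=0}^{d+l}(i+\frac12)z}\prod_{i=0}^{l-1}\frac{\big((i+\frac12)z\big)^n}{-4(i+1)z}.
\]
All other $I_{d,m}$ are zero. The terms with $m=0$ form the small $J$-function of $M$. So
\begin{align}
I&=J_M+x\delta/z+O(x^2),\label{eq-Ix}\\
I|_{Q=0}&=1+x\delta/z-x^2p/z^2+O(z^{n-3})\,\delta+O(z^{n-4})\,p.\label{eq-IQ}
\end{align}

\begin{lemma}\label{lem-I}
We have $\square_1I=\square_2I=0$, and
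\begin{equation}\label{eq-rel}
\theta_Hy\,I=2Qx\,I,\qquad y^2I=\big(4Q-(\theta_H-\tfrac12xy)^n\big)I .
\end{equation}
The $\C[z][[Q,x]]$-span $T$ of $I,\theta_HI,\dots,\theta_H^nI,yI$ is stable under $\theta_H$ and $y$.
\end{lemma}
\begin{proof}
The two equations $\square_iI=0$ amount to
\begin{gather*}
mz(H+dz)I_{d,m}=I_{d-1,m-1},\\
(H+(d-m)z)^nI_{d,m}=2(m+1)z\big(2H+(2d-2m-1)z\big)I_{d,m+1}.
\end{gather*}
These follow from the definitions. The first one holds at $d=0$ because $H^{n+1}=H\delta=0$. The second one holds at $m=d-\frac12$ because there $2d-2m-1=0$ and $H\delta=0$.

Dividing $\square_1I=0$ by $x$ gives the first relation in (\ref{eq-rel}). The equation $\square_2I=0$ then reads
\[
x^2\theta_h^nI=(2\theta_H-xy+z)xy\,I=4Qx^2I-x^2y^2I,
\]
which is the second relation.

Let $T'$ be the span of all $\theta_H^ay^bI$. Modulo $(Q,x,z)$, the operators in (\ref{eq-rel}) become $\theta_Hy$ and $y^2+\theta_H^n$. The quotient of $\C[\theta_H,y]$ by these two has the basis $1,\theta_H,\dots,\theta_H^n,y$. Since $Q$ and $z$ have positive degrees, induction on the degree gives $\theta_H^ay^bI\in T+xT'$. Iterating, and passing to the $x$-adic limit, we get $T'=T$.
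\end{proof}

The small quantum cohomology of $M$ is generated by $H$ and $\delta$, with the relations (\cite{Bea95})
\begin{equation}\label{eq-QHM}
H^{\diamond(n+1)}=4QH,\qquad H\diamond\delta=0,\qquad \delta\diamond\delta=4Q-H^{\diamond n}.
\end{equation}
Put $\sfH=H\diamond$ and $\sfD=\delta\diamond$. After inverting $Q$, the operator $\sfH$ is semisimple and its kernel has rank 2. Let $\Pi$ be the orthogonal projection onto the kernel. Then $\sfD=\sfD\Pi$, and $\sfD$ has the eigenvalues $\pm2\sqrt Q$ on the kernel.

\begin{lemma}\label{lem-compress}
If $B$ is homogeneous of degree $e$ and commutes with $\sfH$, then $\Pi(Q\partial_QB)\Pi=\frac enB\Pi$.
\end{lemma}
\begin{proof}
The vectors $\delta$ and $Q^{-1/2}\delta\diamond\delta$ form a basis of the kernel. The first is constant, and the second is ambient with constant norm. So their derivatives are orthogonal to the kernel. Both have degree $\frac n2$, so the matrix of $B$ in this basis is $Q^{e/n}$ times a constant matrix.
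\end{proof}

We now identify $T$. The argument is an unfolding in the spirit of \cite{HM04}. The double eigenvalue $0$ of $\sfH$ is handled by homogeneity.

\begin{proposition}\label{prop-sigma}
There is $\sigma=x\delta+O(x^2)\in H^*(M)[[Q,x]]$, homogeneous of degree 1, such that
\[
T=S_{M,\sigma}^*\,H^*(M)[z][[Q,x]].
\]
Moreover $\sigma|_{Q=0}=x\delta$.
\end{proposition}
\begin{proof}
Let $\sigma$ be any homogeneous series of degree 1 that is divisible by $x$. By (\ref{eq-Ix}), the assertion holds modulo $x$. So Birkhoff factorization gives a unique $g=1+g_1/z+g_2/z^2+\cdots$, with $g\equiv1\bmod x$, such that $T=S_\sigma^*\,g\,H^*(M)[z][[Q,x]]$. Put
\[
C_x=(\partial_x\sigma)\star_\sigma,\qquad C_Q=(H+Q\partial_Q\sigma)\star_\sigma .
\]
These operators commute, and $\partial_xC_Q=Q\partial_QC_x$. In the frame $S^*_\sigma g$, the operator $y$ has the matrix $B_x=g^{-1}C_xg+g^{-1}z\partial_xg$. This matrix has no positive powers of $z$, and by Lemma \ref{lem-I} it has no negative ones. The same applies to the matrix $B_Q$ of $\theta_H$. Since $y$ and $\theta_H$ commute, we get
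\begin{equation}\label{eq-B}
B_x=C_x+\partial_xg_1,\qquad B_Q=C_Q+Q\partial_Qg_1,\qquad [B_x,B_Q]=0 .
\end{equation}
Suppose $g\equiv1\bmod x^m$. The coefficient of $x^{m-1}$ in $B_x$ shows that $g\equiv1+x^mA/z\bmod x^{m+1}$, with $A$ independent of $z$. We claim that $A=a\diamond$ for some $a\in H^*(M)[Q]$. Replacing $\sigma$ by $\sigma+x^ma$ then gives $g\equiv1\bmod x^{m+1}$, and $\sigma$ is constructed by induction.

For $m=1$ take $\sigma=0$. Then $A$ is the action of $y$ on $T/(x,z)T$. Comparing (\ref{eq-rel}) with (\ref{eq-QHM}) gives $A=\sfD$.

Let $m\geq2$. Now $C_x=\sfD+O(x)$ and $C_Q=\sfH+xQ\partial_Q\sfD+O(x^2)$. Write $g_1=x^mA+x^{m+1}A'+\cdots$. The coefficients of $x^{m-1}$ and $x^m$ in $[B_x,B_Q]=0$ give
\[
[A,\sfH]=0,\qquad m[A,Q\partial_Q\sfD]+(m+1)[A',\sfH]+[\sfD,Q\partial_QA]=0 .
\]
Multiply the second equation by $\Pi$ on both sides. The degrees of $\sfD$ and $A$ are $\frac n2$ and $1+m(\frac n2-1)$. So Lemma \ref{lem-compress} gives
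\[
\frac{1-m}{n}\,[\sfD,A]\,\Pi=0 .
\]
Hence $A$ commutes with both generators $\sfH$ and $\sfD$. It is therefore the multiplication by $a=A\one$.

At $Q=0$ we have $S_\sigma^*=e^{\sigma/z}$. Both $e^{-\sigma/z}I$ and, by (\ref{eq-IQ}), $e^{-x\delta/z}I$ are units of $H^*(M)[z][[x]]$. So $e^{(\sigma-x\delta)/z}$ has no pole in $z$, and $\sigma=x\delta$ at $Q=0$.
\end{proof}

\subsection{The decomposition}

Let $\cM_N=H^*(N)\otimes K[[Q,z]]$, with the operators $\theta_H$ and $\theta_E$. Let $\cM_M=H^*(M)\otimes K[[Q,z]]$, with $\theta_H=zQ\partial_Q+C_Q$ and $\theta_E=-zq\partial_q+\frac12xC_x$. This is the quantum connection of $M$ pulled back by $\sigma$. For $u\in K[[Q]]$, let $\cM_u$ be the module of rank one with connection $zd+du$ and with a generator of norm 1 and degree $\frac n2$. Each of these modules has the flat pairing $(f(-z),g(z))$.

\begin{theorem}\label{thm-model0}
There are $u_1,\dots,u_{n-2}\in K[[Q]]$ and a homogeneous isomorphism
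\[
\Phi:\cM_N\xrightarrow{\ \sim\ }\cM_M\oplus\cM_{u_1}\oplus\dots\oplus\cM_{u_{n-2}}
\]
that preserves the connections and the pairings. Let $e_i$ be the generator of $\cM_{u_i}$. Then:
\begin{enumerate}
\item[(i)] modulo $Q$, we have $\Phi(H^a)=H^a$ for $1\leq a\leq n$;
\item[(ii)] modulo $(Q,z)$, we have $\Phi(\one)\in\one+Kp+\sum a_ie_i$, where the $a_i$ are units of $K$;
\item[(iii)] the multiplication by $c_1(N)$ has $2n$ distinct eigenvalues.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemmas \ref{lem-presentation} and \ref{lem-I} and Proposition \ref{prop-sigma}, the rule $\one\mapsto(S_\sigma^*)^{-1}I$ defines a flat map $\Phi_M:\cM_N\to\cM_M$. It is surjective, because $y=2x^{-1}\theta_E$.

Modulo $(Q,z)$, the module $\cM_N$ is the algebra $K[H,E]/(HE,\,h^n-4qhE)$. On it $h$ has $n-2$ simple nonzero eigenvalues $h_i$, the roots of $h_i^{n-2}=-4q$, and $H$ kills their eigenvectors. On $\cM_M$ modulo $(Q,z)$, the operator $\theta_h$ is the nilpotent class $H-\frac12x\delta$. Hence $\mathcal{K}=\ker\Phi_M$, which has rank $n-2$, reduces to the span of these eigenvectors. The pairing is nondegenerate there. So $\cM_N=\mathcal{K}^\perp\oplus\mathcal{K}$, and $\Phi_M$ maps $\mathcal{K}^\perp$ isomorphically onto $\cM_M$.

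We diagonalize $\mathcal{K}$ in the usual way. The differences $h_i-h_j$ are units, so $\theta_h$ can be made diagonal order by order in $Q$ and $z$. Then $\theta_H$, which commutes with it, is diagonal too, and the summands are orthogonal. Since $n$ is even, each summand has a homogeneous generator of norm 1. Its connection form $\sum_jz^j\omega_j$ is closed, and $\omega_j=0$ for odd $j$ because the norm is constant. For even $j$, the form $\omega_j$ has degree $1-j\neq0$, so $\omega_j=d\varphi_j$ with $\varphi_j$ homogeneous. Multiplying the generator by $\exp(-\sum_{j\geq2}z^{j-1}\varphi_j)$ preserves its norm and gives $e_i$, with $u_i=\varphi_0$. We have $u_i\equiv(n-2)h_i\bmod Q$. This defines $\Phi$.

Modulo $Q$, the operator $\theta_H$ is $H\cup$ on $\cM_N$ and on $\cM_M$, and is zero on each $\cM_{u_i}$. Also $\Phi_M(\one)\equiv e^{-x\delta/z}I$. So (i) and (ii) follow from (\ref{eq-IQ}). The $a_i$ are units because the $e_i$ reduce to normalized idempotents.

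We compare the pairings on $\mathcal{K}^\perp\cong\cM_M$. They differ by a flat endomorphism $G$ of $\cM_M$, of degree 0. Put $\Gamma=S_\sigma^*G(S_\sigma^*)^{-1}$. It commutes with $\partial_q$ and with $zQ\partial_Q+H\cup$. As $H\cup$ is nilpotent, $\Gamma$ is independent of $q$ and $Q$, and commutes with $H\cup$. At $Q=0$ we find that $G=e^{-x\delta/z}\Gamma e^{x\delta/z}$ has no pole in $z$. The coefficient of $x^0$ shows that $\Gamma$ has no pole, so $\Gamma$ does not raise cohomological degrees. Hence $\Gamma H^a=bH^a$ for all $a\geq0$, and $\Gamma\delta=b'\delta$, with constants $b,b'$. The coefficient of $x^1$ gives $b=b'$. By (i), evaluating both pairings on $(\one,H^n)$ at $Q=0$ gives $b=1$.

For (iii), note that the Euler field is $nQ\partial_Q+(1-\frac n2)x\partial_x$. On $\cM_M/z$ it acts by
\[
n\sfH+x\big(nQ\partial_Q\sfD+(1-\tfrac n2)\sfD\big)+O(x^2).
\]
The $n$ nonzero eigenvalues of $\sfH$ are simple. By Lemma \ref{lem-compress}, the compression of the linear term to $\ker\sfH$ is $x\sfD$. So the two remaining eigenvalues are distinct, with leading terms $\pm2x\sqrt Q$. All these $n+2$ eigenvalues vanish at $Q=0$, where the $u_i$ are distinct and nonzero.
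\end{proof}

\section{The quadric cone in all genera}\label{sec-allgenera}

\subsection{The transition operator}

Put
\[
R(z)=\Phi(-z)^{-1},\qquad R_\circ=R|_{Q=0},\qquad S_\circ=S_{N,0}|_{Q=0},\qquad \cT=\cT_a,
\]
with $a=\sum a_ie_i$ as in Theorem \ref{thm-model0}. We let $e^{x\delta/z}$ act as the identity on the $e_i$. The three symplectic transformations $e^{x\delta/z}$, $R_\circ$ and $S_\circ$ fix $H,\dots,H^n$. For $S_\circ$ this holds because it counts curves inside $E$. So each of them is the identity on $\Hout$, and they restrict to maps
\[
\langle\one,\delta,p,e_i\rangle\xrightarrow{e^{x\delta/z}}\langle\one,\delta,p,e_i\rangle\xrightarrow{R_\circ}\langle\one,E,\dots,E^{n-1},p\rangle\xrightarrow{S_\circ^{-1}}\langle\one,E,\dots,E^{n-1},p\rangle
\]
that \emph{fix the point class}. By (\ref{eq-split}), these maps make sense at any node of any nodal degeneration, if we extend them by the identity on the orthogonal complement.

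\begin{definition}
The \emph{transition operator} is $\sO=\widehat S_\circ^{\,-1}\,\widehat R_\circ\,(e^{x\delta/z})^\wedge$.
\end{definition}

Let $s$ stand for any set of further variables, such as $Q$ and $t^{\mathrm{out}}$. Put
\[
\mathscr{G}=K[t^\delta,t^p]((\hbar))[[t^\one,s]].
\]
We have $\cD_X\in\mathscr{G}$ for every nodal degeneration. Indeed, by (\ref{eq-Dim}) each coefficient is a polynomial in $t^\delta$ and $t^p$, because $\deg\delta>1$. Also, every genus 0 correlator of degree 0 involves one of the other variables.

\begin{lemma}\label{lem-O}
The series $\sO(G\cT)$ is defined for all $G\in\mathscr{G}$. The map $G\mapsto\sO(G\cT)$ is continuous and linear over $K((\hbar))[[t^\one,s]]$. It commutes with $\partial/\partial s$ and with all $\partial/\partial t^p_k$.
\end{lemma}
\begin{proof}
A symplectic map that fixes $p$ preserves the coordinate $(\cdot,p)$, which is the coefficient of $\one$. So the substitutions in (\ref{eq-quant}) leave $t^\one$ unchanged, and commute with translations along $pz^k$. For the same reason, $\mathcal{W}$ does not contain $t^p$, and $\Delta$ does not contain $\partial/\partial t^\one$. This proves the linearity and the commutation, once we know that all sums are finite.

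The operator $(e^{x\delta/z})^\wedge$ makes an affine substitution in $t^\delta$ and $t^p$. It also multiplies by $e^{\mathcal{W}/2\hbar}$, for a polynomial $\mathcal{W}$ divisible by $t_0^\one$. So it preserves $\mathscr{G}$.

The series $\widehat R_\circ(G\cT)$ is a sum over graphs with one vertex $G$ and with stable Witten-Kontsevich vertices. By the choice of $a$, the translation in the directions $e_i$ is $O(z^2)$. Since $G$ has polynomial coefficients and $\cT$ is tame, finitely many graphs contribute to each monomial.

Finally $J_N=\one+O(z^{-2})$, so $\widehat S_\circ^{\,-1}$ makes a linear substitution in $t$. Its quadratic form vanishes at $t=0$, since this value is a polynomial in $q$ of degree $3-n<0$. So it is defined on all power series.
\end{proof}

\subsection{The transition formula for the quadric cone}

\begin{theorem}\label{thm-model}
There is a nonzero $c\in K((\hbar))$ such that $\sO(\cD_M\cT)=c\,\cD_N$.
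\end{theorem}
\begin{proof}
\emph{Ancestors.} We work over the completed algebraic closure of $\mathrm{Frac}(K)((Q))$. By Theorem \ref{thm-model0} (iii), (Q5) applies to $N$ at $0$ and to $M$ at $\sigma$. The map $R$ is homogeneous, and intertwines the systems (\ref{eq-S}) along the Euler field. So it intertwines the operators $z\partial_z+\mathrm{gr}+U/z$. By uniqueness, $\mathbf{R}_N=R\,(\mathbf{R}_M\oplus1)$ for a suitable choice of signs.

We compare the two units. The ratios of their coordinates, in the basis of normalized idempotents, are the eigenvalues of the multiplication by $\Phi(\one)|_{z=0}$ in the product algebra. By Theorem \ref{thm-model0} (ii), this multiplication is unipotent modulo $Q$. So (Q4) applies, and with (Q1) and (Q5) we obtain
\begin{equation}\label{eq-anc}
\cA_{N,0}\doteq\widehat R\,(\cA_{M,\sigma}\,\cT).
\end{equation}

\emph{Descendants.} Let $u^\circ=u|_{Q=0}$, and put
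\[
G_N=S_{N,0}\,S_\circ^{-1},\qquad G_M=\big(S_{M,\sigma}\oplus e^{(u-u^\circ)/z}\big)\,e^{-x\delta/z}.
\]
Both are congruent to 1 modulo $Q$. Let $H\cup$ act by zero on the $e_i$. Then $S_\circ$, $R_\circ$ and $e^{x\delta/z}$ commute with $H\cup$. So $G_N$ solves
\begin{equation}\label{eq-ODE}
zQ\partial_QF=(H\diamond)F-F(H\cup),
\end{equation}
and $G_M$ solves the corresponding equation on the other side. At order $Q^d$ these equations are solved by inverting $dz-\mathrm{ad}(H\cup)$. Hence the coefficients of $G_N$ and $G_M$ are polynomials in $z^{-1}$, and a solution over $K((z))[[Q]]$ is determined by its value at $Q=0$. Now $RG_M$ and $G_NR_\circ$ both solve (\ref{eq-ODE}), with the value $R_\circ$ at $Q=0$. So they are equal. By (\ref{eq-anc}) and (Q1)--(Q4),
\[
\cD_N\doteq\widehat S_\circ^{\,-1}\,\widehat G_N^{-1}\,\widehat R\,\widehat G_M\,(e^{x\delta/z})^\wedge(\cD_M\cT)\doteq\sO(\cD_M\cT).
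\]

\emph{The constant.} For $V=M$ and $V=N$, the divisor equation reads
\[
Q\partial_Q\cD_V=\Big(-\frac{(Ht_0,t_0)}{2\hbar}-\sum_{k\geq0}(Hv_{k+1})\cdot\frac{\partial}{\partial t_k}+\frac1{24}\int_VH\,c_{n-1}(V)\Big)\cD_V .
\]
The integral is computed on a hyperplane section, so it is the same for $M$ and $N$. As $H\delta=HE=0$, the rest of the operator is also the same. It involves only multiplication by $t^\one$ and $t^{\mathrm{out}}$, and differentiation in $t^{\mathrm{out}}$ and $t^p$. So by Lemma \ref{lem-O} it commutes with $\sO$. Thus $\sO(\cD_M\cT)$ and $\cD_N$ satisfy the same equation, and their ratio is independent of $Q$.
\end{proof}

\section{Proof of the transition formula}\label{sec-locality}

\subsection{Relative invariants of the caps}

Let $V$ be $M$ or $N$, and let $E_\infty\subset V$ be a general hyperplane section. It is a quadric of dimension $n-1$ with normal bundle $\mathcal{O}(1)$. Its cohomology has the basis $h^b$, $0\leq b\leq n-1$. Put
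\[
C_V(\mu)=\mathfrak{z}(\mu)\,\hbar^{\ell(\mu)}Z_{V/E_\infty}(\mu^\vee).
\]
The insertions are taken in $\langle\one,\delta,p\rangle$ for $M$, and in $\langle\one,E,\dots,E^{n-1},p\rangle$ for $N$. On $N$, a class $\beta$ has the weight $q^{-E\cdot\beta}$.

We degenerate $V$ to the normal cone of $E_\infty$. In both cases the new component is a copy of $N$, attached along its divisor $E$. The classes $H^a$, $1\leq a\leq n$, can be moved entirely to this component. Give them new coordinates $s^a_k$. Let $B_d(\mu)$ be the part of $H$-degree $d$ in $Z_{N/E}(\mu)$, with the insertion $t^\one\one+\sum s^aH^a$. Let $\cD_V^{(d)}$ be the coefficient of $Q^d$ in $\cD_V$. Then (\ref{eq-Deg}) gives
\begin{equation}\label{eq-capdeg}
\cD_V^{(d)}\Big(t+\sum_as^aH^a\Big)=\sum_{|\mu|\leq d}B_d(\mu)(t^\one,s)\ C_V(\mu)(t).
\end{equation}
Here $d-|\mu|$ is the degree of the nef class $h$ on the curve in the new component. So $|\mu|=d$ exactly for multiples of the fiber class. The series $B_d(\mu)$ do not depend on $V$.

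\begin{lemma}\label{lem-indep}
The series $B_d(\mu)|_{t^\one=0}$ with $|\mu|=d$ are linearly independent over $\C((\hbar))$.
\end{lemma}
\begin{proof}
A connected component without relative markings has degree zero. Such components contribute the common invertible factor $B_0(\emptyset)$, which we divide out. A component of genus $g$ with $l\geq1$ relative markings contributes $\hbar^{g-1+l}$ to $\hbar^{\ell(\mu)}B_d(\mu)$. So the quotient has no pole in $\hbar$. Its value at $\hbar=0$ is a nonzero multiple of the product, over the parts $(k,h^b)$ of $\mu$, of the series
\[
f_{k,b}(s)=\sum_m\frac1{m!}\big\langle s(\psi),\dots,s(\psi)\,\big|\,(k,h^b)\big\rangle_{0,m,\,k\cdot\mathrm{fiber}} .
\]
It suffices to show that the $f_{k,b}$ with $k\leq d$ are algebraically independent.

The coefficient of $s^a_l$ in $f_{k,b}$ is $\langle\psi^lH^a\,|\,(k,h^b)\rangle$. By dimension it vanishes unless $l+a+b=n-1+k$. The moduli space is fibered over $E$, and $H^a=Hh^{a-1}$, so it also vanishes unless $a+b\leq n$. Thus $l\geq k-1$. For $l=k-1$ we have $a=n-b$, and the coefficient is
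\[
\int_Eh^{n-1}\cdot\big\langle\psi^{k-1}p\,\big|\,(k)\big\rangle^{\PP^1}_0=\frac2{k!},
\]
by \cite{OP06}. So at $s=0$ the Jacobian matrix of the $f_{k,b}$, $k\leq d$, with respect to the $s_l^a$, $l<d$, is triangular and invertible.
\end{proof}

\begin{proposition}\label{prop-caps}
For every $\mu$ we have $C_M(\mu)\in\mathscr{G}$ and $\sO\big(C_M(\mu)\,\cT\big)=c\,C_N(\mu)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem-indep}, we can choose finitely many Taylor coefficients in $s$ of the $B_d(\mu)$, $|\mu|=d$, that form an invertible square matrix at $t^\one=0$. This matrix is then invertible over $\C((\hbar))[[t^\one]]$. Solving (\ref{eq-capdeg}) by induction on $d$, we obtain
\[
C_V(\mu)=\sum_{d\leq|\mu|}L_{\mu,d}\,\cD_V^{(d)}\big|_{t^{\mathrm{out}}=0}.
\]
Here $L_{\mu,d}$ is a polynomial in $\partial/\partial t^{\mathrm{out}}$ and $\partial/\partial t^p$, with coefficients in $\C((\hbar))[[t^\one]]$. It is the same for $V=M$ and $V=N$. By Lemma \ref{lem-O}, the operator $\sO$ commutes with $L_{\mu,d}$, with taking the coefficient of $Q^d$, and with setting $t^{\mathrm{out}}=0$. Now apply Theorem \ref{thm-model}.
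\end{proof}

\subsection{The general case}

\begin{theorem}\label{thm-main}
For every nodal degeneration of even dimension $n\geq4$,
\begin{equation}\label{eq-main}
\sO_1\cdots\sO_r\big(\cD_X\,\cT_1\cdots\cT_r\big)=c_1\cdots c_r\,\cD_Y .
\end{equation}
\end{theorem}
\begin{proof}
Make a base change of degree 2 in $\mathcal{X}$, ramified at the special point, and blow up the nodes of the total space. The result is a smooth total space with special fiber $Y\cup M_1\cup\dots\cup M_r$. Here $M_j$ is a copy of $M$, whose divisor $E_\infty$ is glued to $E_j$. Similarly, the degeneration of $Y$ to the normal cones of the $E_j$ has the special fiber $Y\cup N_1\cup\dots\cup N_r$.

All classes in (\ref{eq-split}) extend over these families, near the special fiber. A class in $\Hout$ extends by zero on the caps. The classes $\delta_j$ and $E_j^a$ extend by zero outside the $j$-th cap. The point class can be placed on any cap, so we write $t^p=t^{p_1}+\dots+t^{p_r}$ with independent summands. By (\ref{eq-Deg}),
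\begin{equation}\label{eq-global}
\cD_X=\sum_{\mu_1,\dots,\mu_r}Z(\mu_1,\dots,\mu_r)\prod_jC_{M_j}(\mu_j),\qquad
\cD_Y=\sum_{\mu_1,\dots,\mu_r}Z(\mu_1,\dots,\mu_r)\prod_jC_{N_j}(\mu_j).
\end{equation}
In both formulas $Z$ is the series of $Y$ relative to $\bigcup E_j$. It depends only on $\hbar$, $Q$, $t^\one$ and $t^{\mathrm{out}}$. The caps are contracted in $X_0$, so they do not contribute to the power of $Q$. For each monomial $Q^\beta$ the sums are finite.

By Lemma \ref{lem-O}, $\sO_j$ commutes with translations of $t^p$. So on a function of $\sum_it^{p_i}$ we may let it act through the variable $t^{p_j}$. It then commutes with multiplication by $Z$ and by the factors with index $i\neq j$. The theorem follows from (\ref{eq-global}) and Proposition \ref{prop-caps}.
\end{proof}

The relative theory of a smooth pair is determined by the two absolute theories and the restriction map in cohomology \cite[Theorem 2]{MP06}. For one node we therefore get:

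\begin{corollary}
The relative invariants of $(Y,E)$, in all genera, are determined by the absolute invariants of $X$ and the class $\delta$.
\end{corollary}

\section{Big quantum cohomology and semisimplicity}\label{sec-QH}

\subsection{The decomposition theorem}

Put $\sigma^\circ=\sum_jx_j\delta_j$. Let $u^\circ\in K^{r(n-2)}$ be the vector whose entries are $n-2$ times the $(n-2)$-th roots of the $-4q_j$.

\begin{theorem}\label{thm-QH}
There are an invertible formal map
\[
\tau\mapsto(\sigma(\tau),u(\tau))\in H^*(X)\oplus\C^{r(n-2)},\qquad\tau\in H^*(Y),
\]
defined over $K[[Q]]$ and congruent to $(\sigma^\circ,u^\circ)$ modulo $(Q,\tau)$, and an isomorphism over $K[[Q,\tau,z]]$ from the quantum connection of $Y$ to the pullback of that of $X$ and $r(n-2)$ points. The isomorphism is homogeneous and preserves the pairings. The differential of the map is an isomorphism of algebras
\[
\big(H^*(Y)\otimes K[[Q,\tau]],\star_\tau\big)\cong\big(H^*(X)\otimes K[[Q,\tau]],\star_{\sigma(\tau)}\big)\times K[[Q,\tau]]^{r(n-2)} .
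\]
\end{theorem}
\begin{proof}
The operators attached to different nodes commute, since they can be made to act on separate variables $t^{p_j}$. We now write $S_\circ$, $R_\circ$ and $\cT$ for the products over all nodes. Curves inside $E_j$ see only its normal bundle, so $S_\circ=S_{Y,0}|_{Q=0}$. Formula (\ref{eq-main}) becomes
\begin{equation}\label{eq-middle}
\widehat S_\circ\cD_Y\doteq\widehat R_\circ\,(e^{\sigma^\circ/z})^\wedge(\cD_X\cT).
\end{equation}
Put
\[
G_Y(\tau)=S_{Y,\tau}S_\circ^{-1},\qquad G_X(\sigma,u)=\big(S_{X,\sigma}\oplus e^{(u-u^\circ)/z}\big)e^{-\sigma^\circ/z}.
\]
As in the proof of Theorem \ref{thm-model}, these are polynomial in $z^{-1}$ at each order in $Q$, $\tau$, $\sigma-\sigma^\circ$ and $u-u^\circ$.

The genus zero part of (\ref{eq-middle}) says that $R_\circ$ maps the Lagrangian cone of $(e^{\sigma^\circ/z})^\wedge(\cD_X\cT)$ to that of $\widehat S_\circ\cD_Y$. By \cite{Giv04}, the tangent spaces of these cones are the spaces $G_X(\sigma,u)^{-1}\mathcal{H}_+$ and $G_Y(\tau)^{-1}\mathcal{H}_+$, where $\mathcal{H}_+$ denotes power series in $z$. The base point of the first cone is translated along the $\delta_jz^k$ and $pz^k$, but the description remains valid there by polynomiality in these variables. So for the given $\tau$ there is a unique $(\sigma,u)$ such that
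\[
R(\tau)=G_Y(\tau)\,R_\circ\,G_X(\sigma,u)^{-1}
\]
preserves $\mathcal{H}_+$, i.e. has no pole in $z$. Modulo $(Q,\tau)$ we have $G_Y=1$. This forces $G_X=1$, so $(\sigma,u)\equiv(\sigma^\circ,u^\circ)$.

By (\ref{eq-S}), $G_Y$ and $G_X$ intertwine the connections at the base points with the full connections, and $R_\circ$ intertwines the two connections at the base points. So $R(\tau)$ is flat. It is symplectic and homogeneous, as its three factors are. Its adjoint is the required isomorphism.

Let $R_0=R(\tau)|_{z=0}$, and let $\xi'$ be the image of a tangent vector $\xi$ under $d(\sigma,u)$. Flatness gives $(\xi\star)R_0=R_0(\xi'\star)$. Applying this to $R_0^{-1}\one$ gives $\xi=R_0(\xi'\star R_0^{-1}\one)$. So the differential has a left inverse, and it is invertible because the ranks agree by (\ref{eq-split}). The same identity shows that it is multiplicative.
\end{proof}

As usual, semisimplicity refers to the even part of the cohomology.

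\begin{corollary}\label{cor-ss}
The quantum cohomology of $Y$ is generically semisimple if and only if that of $X$ is.
\end{corollary}
\begin{proof}
Generic semisimplicity means that the discriminant of the trace form is a nonzero series. By (\ref{eq-Dim}), each coefficient of the discriminant of $X$ is a polynomial in the coordinates along the $\delta_j$. So the translation by $\sigma^\circ$ does not affect whether it vanishes. Now apply Theorem \ref{thm-QH}.
\end{proof}

\subsection{Simple singularities}

\begin{corollary}\label{cor-ADE}
Let $\mathcal{X}\to B$ be a projective flat family over a smooth base. Suppose that a fiber $X_0$ has even dimension $n\geq4$ and only simple singularities, and that the germ $(B,0)$ maps submersively to the product of their miniversal bases. Let $Y$ be the resolution of $X_0$ obtained by repeatedly blowing up singular points. Then $Y$ is reached from a smooth fiber $X$ by a chain of smooth deformations and of transitions as in Theorem \ref{thm-main}. In particular, the quantum cohomology of $Y$ is generically semisimple if and only if that of $X$ is.
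\end{corollary}
\begin{proof}
Fix a singular point $o\in X_0$, with local equation $f$. Let $B'$ be the germ at $o$ of the critical locus of $\mathcal{X}\to B$. By versality $B'$ is smooth, and its general point is the only singular point, a node, of its fiber. Pull the family back to $B'$ and blow up the tautological section. The new family has the special fiber $\mathrm{Bl}_oX_0$, and its general fiber is obtained from $X$ by one nodal transition. By induction it suffices to check that the new family satisfies the hypotheses.

By versality, every perturbation $f+\epsilon\phi$ with $\phi\in\mathfrak{m}^2$ is induced from $B'$, independently of the deformations at the other singular points. In types $D$ and $E$, write $f=g(u,w)+\sum y_i^2$, with coordinates such that the cubic part $g_3$ of $g$ contains $u^3$. The singular points of the blow-up lie in the chart $u=u'w$, $y=y'w$. There the equation is $F=f/w^2$, and $\partial_wF\equiv g_3(u',1)\bmod w$. So the sum of their Tjurina algebras is spanned by the monomials $u'^aw^b$ with $a\leq2$. These are the classes $\phi/w^2$ for $\phi=u^aw^{b+2-a}\in\mathfrak{m}^2$. In type $A$ we have $f=w^{k+1}+\sum y_i^2$, and we take $\phi=w^{b+2}$.

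Up to the number of squares, these are the equations that occur when a Du Val surface singularity is blown up. So the new singularities are simple, and the process terminates.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex-22}
Let $X_n\subset\PP^{n+2}$ be a smooth intersection of two quadrics of even dimension $n\geq4$. Let $\ell$ be a general linear form and $\varphi_1,\varphi_2$ general quadratic forms in $z_1,\dots,z_{n+2}$. The family
\[
z_0\ell+\varphi_1=0,\qquad \varphi_2+\lambda z_0^2=0
\]
is a nodal degeneration at $\lambda=0$, with one node. Projection from the node identifies $Y$ with the blow-up of the quadric $\{\varphi_2=0\}\subset\PP^{n+1}$ along $\{\ell=\varphi_1=0\}$, which is an $X_{n-2}$. So (\ref{eq-main}) relates all invariants of $X_n$, including those with primitive insertions, to those of this blow-up.

By \cite{Iri23}, the quantum cohomology of a blow-up decomposes into that of the base and copies of that of the center. Quadrics are semisimple by (\ref{eq-QHM}), and the del Pezzo surface $X_2$ is generically semisimple \cite{Bay04}. By Corollary \ref{cor-ss} and induction, every $X_n$ is generically semisimple. This is a new proof of the semisimplicity established in \cite{Hu21}.
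\end{example}

\begin{example}
Let $X$ be a cubic hypersurface of even dimension $n\geq4$. For a degeneration with one node, $Y$ is the blow-up of $\PP^n$ along a complete intersection $Z$ of type $(2,3)$ and dimension $n-2$. So the quantum cohomology of $Y$ has two decompositions. One has the factors $X$ and $n-2$ points, and the other has the factors $\PP^n$ and $Z$. For $n=4$, the variety $Z$ is a K3 surface.
\end{example}

The refined form of Dubrovin's conjecture suggests the following question.

\begin{question}
Does the isomorphism of Theorem \ref{thm-QH} have an analytic lift that respects the Stokes structures and is induced, on Gamma-integral structures, by the semiorthogonal decomposition of \cite{Kuz21}?
\end{question}

\begin{thebibliography}{KKPY25}

\bibitem[AB01]{AB01} Abramovich, D.; Bertram, A. The formula $12=10+2\times1$ and its generalizations: counting rational curves on $\mathbf{F}_2$. Contemp. Math. 276 (2001), 83--88.

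\bibitem[AS18]{AS18} Acosta, P.; Shoemaker, M. Quantum cohomology of toric blowups and Landau-Ginzburg correspondences. Algebr. Geom. 5 (2018), 239--263.

\bibitem[ABPZ21]{ABPZ21} Arg\"uz, H.; Bousseau, P.; Pandharipande, R.; Zvonkine, D. Gromov-Witten theory of complete intersections via nodal invariants. arXiv:2109.13323.

\bibitem[Bay04]{Bay04} Bayer, A. Semisimple quantum cohomology and blowups. Int. Math. Res. Not. 2004, no. 40, 2069--2083.

\bibitem[Bea95]{Bea95} Beauville, A. Quantum cohomology of complete intersections. Mat. Fiz. Anal. Geom. 2 (1995), 384--398.

\bibitem[Dub98]{Dub98} Dubrovin, B. Geometry and analytic theory of Frobenius manifolds. Proceedings of the ICM (Berlin, 1998), Vol. II, 315--326.

\bibitem[Giv98]{Giv98} Givental, A. A mirror theorem for toric complete intersections. Progr. Math. 160, Birkh\"auser, 1998, 141--175.

\bibitem[Giv01]{Giv01} Givental, A. Gromov-Witten invariants and quantization of quadratic Hamiltonians. Mosc. Math. J. 1 (2001), 551--568.

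\bibitem[Giv03]{Giv03} Givental, A. $A_{n-1}$ singularities and $n$KdV hierarchies. Mosc. Math. J. 3 (2003), 475--505.

\bibitem[Giv04]{Giv04} Givental, A. Symplectic geometry of Frobenius structures. Frobenius manifolds, Aspects Math. E36, Vieweg, 2004, 91--112.

\bibitem[Gub25]{Gub25} Gubarevich, D. Towards genus 0 Gromov-Witten theory of complete intersection of two quadrics via degeneration. arXiv:2512.18875.

\bibitem[HM04]{HM04} Hertling, C.; Manin, Yu. Unfoldings of meromorphic connections and a construction of Frobenius manifolds. Frobenius manifolds, Aspects Math. E36, Vieweg, 2004, 113--144.

\bibitem[HLR08]{HLR08} Hu, J.; Li, T.-J.; Ruan, Y. Birational cobordism invariance of uniruled symplectic manifolds. Invent. Math. 172 (2008), 231--275.

\bibitem[Hu15]{Hu15} Hu, X. Big quantum cohomology of Fano complete intersections. arXiv:1501.03683.

\bibitem[Hu21]{Hu21} Hu, X. Big quantum cohomology of even dimensional intersections of two quadrics. arXiv preprint, 2021.

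\bibitem[Iri23]{Iri23} Iritani, H. Quantum cohomology of blowups. arXiv:2307.13555.

\bibitem[IX15]{IX15} Iritani, H.; Xiao, J. Extremal transition and quantum cohomology: examples of toric degeneration. arXiv:1504.05013.

\bibitem[ILLW12]{ILLW12} Iwao, Y.; Lee, Y.-P.; Lin, H.-W.; Wang, C.-L. Invariance of Gromov-Witten theory under a simple flop. J. Reine Angew. Math. 663 (2012), 67--90.

\bibitem[KKPY25]{KKPY25} Katzarkov, L.; Kontsevich, M.; Pantev, T.; Yu, T. Y. Birational invariants from Hodge structures and quantum multiplication. arXiv:2508.05105.

\bibitem[KM98]{KM98} Kontsevich, M.; Manin, Yu. Relations between the correlators of the topological sigma-model coupled to gravity. Comm. Math. Phys. 196 (1998), 385--398.

\bibitem[Kuz21]{Kuz21} Kuznetsov, A. Simultaneous categorical resolutions. arXiv:2101.06943.

\bibitem[LLW15]{LLW15} Lee, Y.-P.; Lin, H.-W.; Wang, C.-L. Towards $A+B$ theory in conifold transitions for Calabi-Yau threefolds. arXiv:1502.03277.

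\bibitem[LR01]{LR01} Li, A.-M.; Ruan, Y. Symplectic surgery and Gromov-Witten invariants of Calabi-Yau 3-folds. Invent. Math. 145 (2001), 151--218.

\bibitem[Li02]{Li02} Li, J. A degeneration formula of GW-invariants. J. Differential Geom. 60 (2002), 199--293.

\bibitem[MP06]{MP06} Maulik, D.; Pandharipande, R. A topological view of Gromov-Witten theory. Topology 45 (2006), 887--918.

\bibitem[MS20]{MS20} Mi, R.; Shoemaker, M. Extremal transitions via quantum Serre duality. arXiv:2006.09907.

\bibitem[OP06]{OP06} Okounkov, A.; Pandharipande, R. Gromov-Witten theory, Hurwitz theory, and completed cycles. Ann. of Math. 163 (2006), 517--560.

\bibitem[Tel12]{Tel12} Teleman, C. The structure of 2D semi-simple field theories. Invent. Math. 188 (2012), 525--588.

\bibitem[Vak00]{Vak00} Vakil, R. Counting curves on rational surfaces. Manuscripta Math. 102 (2000), 53--84.

\end{thebibliography}
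\end{document}
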